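# Almost all matroids are non-algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all but an exponentially small fraction of the matroids on an $n$-element set have the Vámos matroid as a minor. Hence almost all matroids are not algebraic over any field. The proof rests on a structure theorem, which shows among other things that almost every matroid of rank $r$ has girth at least $r-1$. The paving conjecture predicts girth at least $r$, and the best previous bound was logarithmic in $n$. We deduce that almost every matroid is asymmetric. Finally, we show that in each positive characteristic there are at least $2^{2^{0.7\sqrt n}}$ algebraic matroids on $n$ elements.

## 1. Introduction

In characteristic zero, algebraic matroids are linear [Ing]. In characteristic $p$ the class is larger and much less understood. The Lindström valuation of Bollen, Draisma and Pendavingh [BDP] and Cartwright [Car] approximates an algebraic matroid by a family of linear ones. Nevertheless, the class is not closed under duality [LL, Gru], and its recognition problem is undecidable [BY].

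This paper concerns the size of the class. We say that *almost all* matroids have a property if the proportion of matroids on $[n]=\{1,\dots,n\}$ having it tends to $1$. It has been conjectured that almost all matroids are non-algebraic; see [Ard, §7].

Ingleton and Main [IM] proved that the *Vámos matroid* $V_8$ is not algebraic over any field. It has rank 4, its ground set consists of four disjoint pairs $A,B,C,D$, and its nonbases are the unions of two pairs other than $C\cup D$. Mayhew, Newman, Welsh and Whittle [MNWW] conjectured that almost all matroids contain any fixed sparse paving matroid, and in particular $V_8$, as a minor. They also conjectured that almost all matroids are paving and that almost all are asymmetric.

The best previous results that I know of are the following.

- Nelson [Nel] proved that for $n\ge12$ there are at most $2^{n^3/4}$ linear matroids on $[n]$. So almost all matroids are non-algebraic in characteristic zero.
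- The minor conjecture is known for uniform matroids and for $P_6,Q_6,R_6$ [PP1, PP3]. Almost every matroid has an $M(K_4)$- or $\mathcal W^3$-minor [vdP].
- Pendavingh and van der Pol proved that almost all matroids have rank $n/2+O(\sqrt n)$ [PP2]. They also obtained girth $\Omega(\log n)$, connectivity $\Omega(\sqrt{\log n})$, and a proportion of nonbases between $\Omega(1/n)$ and $O(\log^3n/n)$ [PP3].
- The automorphism group of almost every matroid is trivial or generated by one transposition [PP4].

Our main result is the following.

**Theorem A.** *For large $n$, all but at most a $2^{-n/3}$ fraction of the matroids on $[n]$ have a $V_8$-minor. In particular, almost all matroids are not algebraic over any field.*

The second sentence follows from [IM], because algebraic matroids are closed under minors. In the same way, almost all matroids violate Ingleton's inequality. Nelson and van der Pol [NP] conjectured a stronger quantitative form of that statement.

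**Theorem B.** *For large $n$, all but at most a $2^{-n/3}$ fraction of the matroids on $[n]$ have the following properties, where $r$ denotes the rank.*

1. *Every $(r-2)$-set is independent, every $(r+2)$-set is spanning, and every $r$-set has rank at least $r-1$.*
2. *There are $\Theta\big(\frac1n\binom nr\big)$ circuit-hyperplanes, and at most $n^{-5/4}\binom nr$ other nonbases.*

**Corollary C.** *Almost all matroids have Tutte connectivity at least $n/2-O(\sqrt n)$ and trivial automorphism group.*

No bound like Nelson's holds in positive characteristic.

**Theorem D.** *For every prime $p$ and all large $n$, at least $2^{2^{0.7\sqrt n}}$ matroids on $[n]$ are algebraic over $\overline{\mathbb F}_p$. In particular, almost all matroids algebraic over $\overline{\mathbb F}_p$ are not linear over any field.*

We do not prove the paving conjecture itself, or the minor conjecture for all sparse paving matroids.

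**Method.** A typical matroid contains four of the five nonbases of a Vámos configuration in about $2^n$ places. We insert the fifth, after removing the nonbases that obstruct it. The choice of place gains about $n$ bits, while the removal loses only about $n/2$ bits. So matroids without a Vámos minor are exponentially outnumbered.

The difficulty is that nonbases can form huge connected families that cannot be removed locally. Sections 3 and 4 exclude such families by a Peierls-type argument. We replace a family by circuit-hyperplanes chosen inside it, and show that the number of choices far exceeds the cost of recovering the family. The idea of encoding a matroid in many ways, by choosing representatives among its nonbases, comes from [PP3]. The new point is that the cost of our encoding is small compared with the size of the individual family.

## 2. Preliminaries

Throughout, $n$ is large, $E=[n]$, and implied constants are absolute. Write $m(n)$ for the number of matroids on $E$, and $m(n,r)$ for the number of rank $r$.

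Let $V=\binom Er$ and $N=|V|$. The *Johnson graph* $J$ has vertex set $V$, and two sets are adjacent if they share $r-1$ elements. We write $\Gamma[X]$ for the set consisting of $X$ and its neighbours. The map $X\mapsto\sum_{x\in X}x \bmod n$ is a proper colouring of $J$ [GS]. Hence

$$\text{every }P\subseteq V\text{ contains at least }2^{|P|/n}\text{ stable sets.}\tag{1}$$

For $F\subseteq E$, put $d(F)=\big||F|-r\big|$ and
$$\langle F\rangle=\{X\in V: X\supseteq F\text{ or }X\subseteq F\}.$$
This is a connected subset of $J$. By a *clique* we always mean a set $\langle Z\rangle$ with $|Z|=r-1$ (a *lower* clique) or $|Z|=r+1$ (an *upper* clique). Distinct cliques share at most two vertices.

For a matroid $M$ of rank $r$, let $K(M)\subseteq V$ be its set of nonbases. By the *components of $M$* we mean the components of the graph $J[K(M)]$. A clique $\langle Z\rangle$ is *full* if it lies in $K(M)$. This means that $Z$ is a dependent $(r-1)$-set or a nonspanning $(r+1)$-set. By submodularity,

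$$\text{any two adjacent nonbases lie in a common full clique.}\tag{2}$$

Thus the one-vertex components are exactly the circuit-hyperplanes. We call them *blocks*.

Complementation identifies $K(M)$ with $K(M^*)$. It exchanges lower with upper cliques, and circuits with hyperplanes. The word "dually" refers to this symmetry.

The following lemma is stated in an equivalent form in [PP3, §1.2].

**Lemma 2.1.** *Let $0<r<n$. Let $K_1$ be a union of components of $M$, and let $S\subseteq V\setminus K_1$ be a stable set with no neighbour in $K_1$. Then $K_1\cup S$ is the set of nonbases of a matroid of rank $r$.*

*Proof.* Let $\mathcal C$ consist of the members of $S$ and the circuits $C$ of $M$ with $|C|\le r$ and $\langle C\rangle\subseteq K_1$. Declare a set dependent if it contains a member of $\mathcal C$ or has more than $r$ elements. The dependent $r$-sets form the set $K_1\cup S\ne V$.

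Circuit elimination needs checking only for distinct $C_1,C_2\in\mathcal C$ with $|C_1\cup C_2|\le r+1$. Then $\langle C_1\rangle$ and $\langle C_2\rangle$ meet or are adjacent, so neither $C_i$ is in $S$. Their union has rank at most $r-1$ in $M$, so it lies in a hyperplane $H$. The connected set $\langle H\rangle\subseteq K(M)$ meets $\langle C\rangle$ for every circuit $C\subseteq H$. So all these circuits belong to $\mathcal C$, and elimination follows from elimination in $M$. ∎

By (1) and Lemma 2.1,
$$2^{N/n}\le m(n,r)\le 2^N.\tag{3}$$
So the matroids with $|r-n/2|>n/100$ form a fraction less than $2^{-n}$ of all matroids.

We may also discard matroids with loops or coloops, as in [MNWW]. At least half of the matroids on $[n-1]$ have rank at least $(n-1)/2$. Each of these has at least $2^{(n-1)/2}$ flats, and hence that many principal extensions. So $m(n)\ge2^{(n-3)/2}m(n-1)$, and the proportion of matroids with a loop or coloop is at most
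$$2n\,m(n-1)/m(n)\le 2n\,2^{-(n-3)/2}.\tag{4}$$

**Until the end of Section 5, fix $r$ with $0.49n\le r\le0.51n$.** Proportions are taken among the matroids of rank $r$ on $E$. We have $N\ge2^{0.999n}$. There are at most $3N$ cliques, and each has between $0.49n$ and $n$ vertices.

We need a container lemma. It follows from the Kleitman–Winston algorithm [KW], which was applied to matroids in [BPP].

**Lemma 2.2.** *Let $t\in\{1,2\}$, $0.48n\le k\le0.52n$ and $N_k=\binom nk$. Let $G$ be the graph on $\binom Ek$ in which distinct $X,Y$ are adjacent if $|X\cup Y|\le k+t$. To each stable set $S$ one can assign a set $T=T(S)\subseteq S$, and a set $U$ depending only on $T$, such that:*

- *$S\subseteq T\cup U$, $\ |T|=O(N_kn^{-t-1/2})$ and $|U|=O(N_kn^{-t})$;*
- *$G[U]$ has maximum degree at most $\sqrt n$;*
- *$T(S')=T$ whenever $T\subseteq S'\subseteq S$.*

*Proof.* Start with $T=\emptyset$ and $U=\binom Ek$. While $G[U]$ has maximum degree greater than $\sqrt n$, take its first vertex $v$ of maximum degree. If $v\in S$, add $v$ to $T$ and delete $v$ and its neighbours from $U$. Otherwise delete only $v$. The run is the same for every $S'$ with $T(S)\subseteq S'\subseteq S$. So only the size bounds need proof.

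Suppose $|U|=\alpha N_k$ at some stage. Let $a_Y$ count the members of $U$ inside a $(k+t)$-set $Y$. The mean of $a_Y$ is $\bar a=\alpha\binom{k+t}t$, and by convexity
$$\sum_Ya_Y(a_Y-1)\ge(\bar a-1)|U|\binom{n-k}t.$$
Two distinct $k$-sets lie in at most $n^{t-1}$ common sets $Y$. So there are constants $c,c'>0$ such that, whenever $\alpha\ge c'n^{-t}$, the maximum degree is at least $c\alpha n^{t+1}>\sqrt n$.

While $\alpha\ge c'n^{-t}$, each addition to $T$ therefore multiplies $|U|$ by at most $1-cn^{t+1}/N_k$. There are $O(N_kn^{-t-1}\log n)$ such additions. Each later addition removes at least $\sqrt n$ of the $O(N_kn^{-t})$ remaining vertices. ∎

## 3. Recovering a component from a stable subset

A *cluster* is a connected set $P\subseteq V$ with $|P|\ge2$ that is the set of nonbases of a loopless and coloopless matroid $M_P$ of rank $r$. By Lemma 2.1, every component of a loopless and coloopless matroid is a single block or a cluster.

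In this section $P$ is a cluster, $s=|P|$, and all matroid terms refer to $M_P$.

### 3.1 The structure of a cluster

Let $P_1$ be the set of members of $P$ of rank $r-1$. Each $X\in P_1$ contains a unique circuit $C_X$ and spans a hyperplane $H_X$. The full cliques through $X$ are $\langle X-x\rangle$ for $x\in X\setminus C_X$, and $\langle X+y\rangle$ for $y\in H_X\setminus X$.

If $F$ is a nonspanning circuit or a dependent hyperplane, put $\Lambda(F)=\langle F\rangle\cap P_1$. The sets $\Lambda(C)$ for circuits $C$ partition $P_1$. So do the sets $\Lambda(H)$ for hyperplanes $H$.

**Lemma 3.1.** *$P_1$ is nonempty and connected.*

*Proof.* The graph on $\Lambda(C)$ is the basis graph of the truncation of $M_P/C$, so it is connected. Dually, $\Lambda(H)$ is connected. If $C\subseteq H$, then $\Lambda(C)$ meets $\Lambda(H)$: take $c\in C$, extend $C-c$ to a basis of $H$, and add $c$.

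Hence, for $X\in P$, the sets $\Lambda(C)$ with $C\subseteq X$ and $\Lambda(H)$ with $H\supseteq X$ all lie in one component $\kappa(X)$ of $J[P_1]$. By (2), adjacent members of $P$ contain a common circuit or lie in a common hyperplane. So $\kappa$ is constant on $P$. Finally, $X\in\kappa(X)$ for $X\in P_1$. ∎

Put $g=n/20$ and $h=n^{1/4}$. We use the following terms.

- A circuit or cocircuit is *short* if its size is at most $g$, and *tiny* if its size is at most $h$. Let $P_0\subseteq P$ consist of the $r$-sets that contain a short circuit or avoid a short cocircuit.
- An $(r-1)$-set is *narrow* if it avoids a short cocircuit. An $(r+1)$-set is *narrow* if it contains a short circuit. The other sets of these two sizes are *wide*.
- A *plain* set is a wide circuit of size $r-1$ or a wide hyperplane of size $r+1$. A clique $\langle Z\rangle$ is narrow, wide or plain if $Z$ is.
- A *deep* set is a circuit properly contained in a wide $(r-1)$-set, or a hyperplane properly containing a wide $(r+1)$-set.

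Thus every wide full clique is plain or is contained in $\langle F\rangle$ for a deep set $F$.

If an $(r-1)$-set $Z$ avoids a short cocircuit $D$, we call the sets
$$Z+y\qquad(y\in D)\tag{5}$$
*twins* of one another. Dually, if an $(r+1)$-set $Z$ contains a short circuit $C$, the sets $Z-y$ for $y\in C$ are twins. Twins have equal rank. A *twin class* is a class with at least two members of the equivalence relation on $P_1$ generated by being twins.

Circuits and cocircuits have at least two elements, so

$$\text{a vertex of }P_1\text{ on a narrow clique lies in }P_0\text{ or in a twin class.}\tag{6}$$

Taking $y\notin D\cup Z$ in (5) gives a member of $P_0$. So every vertex of a twin class has a neighbour in $P_0$.

A *cell* is a plain clique or a twin class disjoint from $P_0$. A vertex of a full clique is *private* if it lies in no other full clique. A vertex of a twin class is *private* if every full clique through it is narrow. A cell is *open* if it has at least two private vertices, and *closed* otherwise.

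**Lemma 3.2.** *Private vertices of distinct cells are distinct and nonadjacent.*

*Proof.* Let $X$ be private in a plain clique $L$. By (2), any vertex of $P$ equal or adjacent to $X$ lies in $L$. Since $L$ is full and wide, that vertex is not private in another cell.

Now let $X$ and $Y$ be adjacent private vertices of cells that are twin classes. By (2) they share a full clique, which must be narrow. Neither lies in $P_0$, so they are twins and belong to the same cell. ∎

**Lemma 3.3.**

(a) *The sum of $d(F)$ over all deep sets $F$ is $O(s/n^2)$.*

(b) *There are $O(s/n)$ plain sets.*

(c) *The sum of $d(H)^2$ over all hyperplanes $H$ containing a plain circuit is $O(s/n)$. The dual statement also holds.*

(d) *Let $P_{00}$ consist of the $r$-sets that contain a tiny circuit or avoid a tiny cocircuit. Only $O(h^3s/n^2)$ plain cliques have a vertex within distance 1 of $P_{00}$.*

*Proof.* By duality we need only treat circuits in (a), (b) and (d).

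Let $Z$ be a wide $(r-1)$-set of rank $r-2$. There are more than $g$ elements $y\notin\operatorname{cl}(Z)$, and for each there are more than $g$ elements $y'\notin\operatorname{cl}(Z+y)$. Hence

$$Z\text{ lies in at least }g^2/2\text{ spanning }(r+1)\text{-sets.}\tag{7}$$

(a) Let the circuit $C$ be properly contained in a wide $(r-1)$-set $Z'$. Take $c\in C$. Extend $C-c$ to a basis of $Z'$, and then to an independent $(r-2)$-set $I$. The set $Z=I+c$ spans $Z'$, so it is wide.

Deleting an element of $Z\setminus C$ from one of the sets in (7) gives a member of $\Lambda(C)$, and these members are distinct. As $d(C)\ge2$,
$$|\Lambda(C)|\ge(d(C)-1)g^2/2\ge d(C)g^2/4.$$
Now sum over $C$.

(b) A plain circuit $Z$ has $|\Lambda(Z)|=|E\setminus\operatorname{cl}(Z)|>g$.

(c) Let $Z\subseteq H$ be a plain circuit, put $d=d(H)$, and fix $X=Z+e\in\Lambda(H)$. For each $z\in Z$, the set $X-z$ is a basis of $H$. This gives $(r-1)d$ members $X-z+y$ of $\Lambda(H)$, with $y\in H\setminus X$.

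Next take distinct $y,y'\in H\setminus X$, and $z\in Z$. Since $y'$ is not a loop, there is $z'\in X-z$ such that $X-z-z'+y'$ is a basis of $H$. Then $X-z-z'+y+y'\in\Lambda(H)$. This gives at least $(r-1)/2$ further members for each pair $\{y,y'\}$. So $|\Lambda(H)|\ge(r-1)d^2/4$. Now sum over $H$.

(d) Let $V_j$ consist of the $X\in V$ for which the minimum of $|C\setminus X|$ over tiny circuits $C$ equals $j$. Then $|V_0|\le s$. A vertex of $V_{j+1}$ has at least $r-h$ neighbours in $V_j$. A vertex of $V_j$ has at most $hn$ neighbours in $V_{j+1}$, because an element of a fixed minimizing circuit must be removed. So $|V_{j+1}|\le3h|V_j|$. Together with the dual bound, this shows that $O(h^3s)$ vertices lie within distance 3 of $P_{00}$.

By double counting, only $O(h^3s)$ sets of size $r+1$ have all their $r$-subsets within distance 3 of $P_{00}$. Let $Z$ be a plain circuit whose clique has a vertex within distance 1 of $P_{00}$. Every set in (7) then has this property, and has $Z$ as its unique circuit. So there are $O(h^3s/g^2)$ such $Z$. ∎

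The next lemma selects a small family of sets to be described explicitly.

**Lemma 3.4.** *One can mark circuits of size less than $r$ and hyperplanes of size greater than $r$ so that $\sum_{F\text{ marked}}d(F)=O(sn^{-6/5})$ and the following hold.*

(M1) *Every deep set is marked.*

(M2) *Every closed cell that is a twin class meets $\langle F\rangle$ for some marked $F$.*

(M3) *If $Z$ is a plain circuit and $\langle Z\rangle$ is closed, then $Z$ is marked or lies in two marked hyperplanes. The dual statement holds for plain hyperplanes.*

*Proof.* Mark all deep sets and all plain sets counted in Lemma 3.3(d). Put $\pi=n^{-1/5}$, and make the following further choices independently.

- Mark each plain set with probability $\pi$.
- Mark each hyperplane $F$ containing a plain circuit, and each circuit $F$ contained in a plain hyperplane, with probability $\min(1,\pi d(F))$.

By Lemma 3.3, the expected value of $\sum d(F)$ is
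$$O(s/n^2+h^3s/n^2+\pi s/n)=O(sn^{-6/5}).$$

Consider a closed cell $\tau$ that is a twin class. If $\tau$ meets $\langle F\rangle$ for a deep $F$, then (M2) holds. Otherwise all its vertices but at most one lie on plain cliques. The class contains a family $A$ of the form (5) or its dual, with $|A|\ge2$.

If $|A|\le h$, every vertex of $A$ has a neighbour in $P_{00}$. So $\tau$ meets a plain clique that we have marked. If $|A|>h$, then at least $(h-1)/2$ plain cliques meet $\tau$, since each meets the narrow clique containing $A$ in at most two vertices. So (M2) fails for $\tau$ with probability at most $e^{-\pi(h-1)/2}\le n^{-2}$.

Next let $Z$ be a plain circuit with $\langle Z\rangle$ closed. As $H$ runs over the hyperplanes containing $Z$, the sets $H\setminus\operatorname{cl}(Z)$ partition $E\setminus\operatorname{cl}(Z)$. They have sizes at most $d(H)+1$. If $d(H)=0$, then $H$ is a private vertex of $\langle Z\rangle$, so this happens at most once. Hence every hyperplane $H'\supseteq Z$ satisfies
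$$g<|E\setminus H'|\le1+2\sum_{H\supseteq Z,\ H\ne H'}d(H).$$
There are at most $n$ choices of $H'$. So the probability that at most one marked hyperplane contains $Z$ is at most $ne^{-\pi(g-1)/2}\le n^{-2}$. The dual case is the same.

There are $O(s)$ cells, and each failure can be repaired by marking one plain set. The repairs add $O(s/n^2)$ to the expectation. Some outcome therefore satisfies the stated bound. ∎

### 3.2 Decoding

A set $K'\subseteq V$ *misses* a cell if it contains no private vertex of that cell.

**Proposition 3.5.** *Let $K'\subseteq V$ and $s,u\ge0$. Consider the clusters $P$ of size $s$ such that*

- *no vertex of $K'\setminus P$ has a neighbour in $P$, and*
- *$K'$ misses at most $u$ open cells of $P$.*

*There are at most $N\,n^{O(1+u+sn^{-6/5})}$ of them.*

*Proof.* We give a short description from which a decoder who knows $K'$ can recover $P$.

Mark sets as in Lemma 3.4. In addition, mark $Z$ for each missed open clique $\langle Z\rangle$, and mark one vertex of each missed open twin class. Then
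$$\sum_{F\text{ marked}}(d(F)+3)\le t:=\big\lceil c(1+u+sn^{-6/5})\big\rceil$$
for an absolute constant $c\ge1$.

**Initial data.** The decoder receives a vertex $X_0\in P_1$, a full clique $L_0$ through $X_0$, and a basis $B_0$ adjacent to $X_0$. There are $Nn^{O(1)}$ possibilities.

The decoder also receives the lists of short circuits and short cocircuits. These take at most $2^{0.3n}$ bits. If either list is nonempty, then $s\ge|P_0|\ge2^{0.9n}$. So for each $s$ the lists have at most $2^{sn^{-6/5}}$ possibilities. They determine $P_0$ and tell the decoder which sets are wide.

**The process.** The decoder maintains a list $Q\subseteq P$ of distinct vertices, initially $P_0\cup L_0$. It also maintains a family of *known* circuits and hyperplanes. Initially these are the short circuits and the complements of the short cocircuits. New vertices are appended to $Q$ in a fixed deterministic order.

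At each step, the decoder *visits* the first unvisited vertex $X$ of $Q$. We then *announce* every marked set $F$, not previously announced, such that $\langle F\rangle$ meets $\Gamma[X]$. We do so by listing $F\triangle X$, which has at most $d(F)+2$ elements. The decoder adds $\langle F\rangle$ to $Q$. It records $F$ as a known circuit if $|F|<r$, and as a known hyperplane if $|F|>r$.

The decoder then applies the following rules and their duals until they add nothing.

- **(R1)** Suppose $H$ is a known hyperplane, $X'\in Q\cup K'$ and $|X'\setminus H|=1$. Add $\langle X'\cap H\rangle$ to $Q$.
- **(R2)** Suppose $\langle Y\rangle\subseteq Q$ is an upper clique containing a visited vertex, $X'\in Q\cup K'$ and $|X'\setminus Y|=1$. Suppose also that $X'\cup Y$ contains a wide $(r+1)$-set and lies in no known hyperplane. Add $\langle X'\cap Y\rangle$ to $Q$.

The process stops when every vertex of $Q$ has been visited.

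**The rules preserve $Q\subseteq P$.** In both rules $X'$ has a neighbour in $P$. So $X'\in P$, by the hypothesis on $K'$.

In (R1), $\operatorname{rk}(X'\cap H)=\operatorname{rk}(X')-1\le r-2$, so the added clique is full.

In (R2), a hyperplane containing $X'\cup Y$ would be deep. It would contain a visited vertex, so it would be known. Hence $X'\cup Y$ is spanning. Submodularity gives $\operatorname{rk}(X'\cap Y)\le2(r-1)-r=r-2$, so the added clique is full.

**At the end, $P_1\subseteq Q$.** We first show that every twin class lies in $Q$. By (R1) and its dual, it suffices that the class meets $Q\cup K'$. This is clear if the class meets $P_0$, or if it is an open cell that is not missed. Every other class has a vertex in $\langle F\rangle$ for a marked $F$. That vertex has a neighbour in $P_0\subseteq Q$, so $F$ was announced.

By (6), every vertex of $P_1$ on a narrow clique is therefore in $Q$.

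Also, every vertex of $Q$ lies in a clique contained in $Q$. Indeed, everything added to $Q$ is a union of cliques, except for the marked vertices of twin classes. For those vertices, (R1) or its dual supplies a clique.

Suppose now that $P_1\not\subseteq Q$. By Lemma 3.1, some $X\in P_1\cap Q$ has a neighbour in $P_1\setminus Q$. By (2), the two lie in a full clique $\langle Z\rangle\not\subseteq Q$, and this clique must be wide. By duality, assume $|Z|=r-1$.

No circuit contained in $Z$ is marked, because it would have been announced by the time $X$ was visited. By (M1), $Z$ is therefore an unmarked plain circuit. Since $C_X=Z$, the only full lower clique through $X$ is $\langle Z\rangle$. So $X$ lies in an upper clique $\langle Y\rangle\subseteq Q$. We have $Y\subseteq H_X$, and in particular $|H_X|>r$.

We claim that there is a vertex $X'=Z+f\in Q\cup K'$ with $f\notin H_X$.

- If $\langle Z\rangle$ is open, it is not missed, because $Z$ is unmarked. Take a private vertex $X'\in K'$ of $\langle Z\rangle$. It is not contained in $H_X$, for otherwise it would lie in a full upper clique.
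- If $\langle Z\rangle$ is closed, (M3) gives a marked hyperplane $H\ne H_X$ containing $Z$. The set $\langle H\rangle$ meets $\Gamma[X]$, so $H$ was announced. Take $f\in H\setminus H_X$.

The $(r+1)$-set $X+f$ is spanning. Its only circuit is $Z$, so it is wide. The set $X'\cup Y$ contains $X+f$, and so lies in no hyperplane. Thus (R2) adds $\langle X'\cap Y\rangle=\langle Z\rangle$ to $Q$, a contradiction.

**Recovering $P$.** The bases of $M_P$ form a connected subset of $J$ disjoint from $Q$. Every nonbasis adjacent to a basis lies in $P_1\subseteq Q$. So the set of bases is the component of $J-Q$ containing $B_0$, and this determines $P$.

**Counting descriptions.** Write the announcements as one word over $E\cup\{\mathsf{end},\mathsf{next}\}$. Here $\mathsf{end}$ closes an announcement and $\mathsf{next}$ closes a step. There are at most $s$ symbols $\mathsf{next}$ and at most $t$ other symbols. After padding, the number of possible words is at most $\binom{s+t}t(n+1)^t$. This is $n^{O(t)}$, because $s/t\le n^{6/5}$. ∎

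**Corollary 3.6.** *Let $\mathcal P$ be a family of clusters of size $s$. Suppose that each contains at least $G$ stable sets that miss at most $u$ of its open cells. Then the proportion of matroids with a component in $\mathcal P$ is at most*
$$N\,n^{O(1+u+sn^{-6/5})}/G.$$

*Proof.* Take a matroid $M$, a component $P\in\mathcal P$ of $M$, and one of these stable sets $S\subseteq P$. By Lemma 2.1, the set $K'=(K(M)\setminus P)\cup S$ equals $K(M')$ for a matroid $M'$ of rank $r$. The pair $(M',P)$ determines $M$ and $S$. There are at most $m(n,r)$ choices of $M'$, and Proposition 3.5 bounds the number of choices of $P$ for each. ∎

## 4. The structure of almost all matroids

Call a matroid *tame* if it satisfies property 1 of Theorem B and each of its components contains at most $n/100$ full cliques.

Suppose property 1 holds. Then full lower cliques come from circuits, and full upper cliques come from hyperplanes. Two full lower cliques are disjoint, since a common vertex would have rank at most $r-2$. Dually, two full upper cliques are disjoint. If the matroid is tame, every full clique also has at least $0.49n-2n/100\ge n/3$ private vertices.

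**Proposition 4.1.** *The proportion of matroids that are loopless and coloopless but not tame is at most $2^{-n}$.*

*Proof.* A failure of property 1 is witnessed by a connected set of nonbases. This set is $\langle F\rangle$ with $d(F)=2$, or $\Gamma[F]$ with $F\in V$. So each matroid in question has a component $P$ that is a cluster and for which $M_P$ is not tame. We apply Corollary 3.6 for each value of $s=|P|$.

**Clusters with $s\ge n^{2.15}$.** Suppose $P$ has at least $sn^{-1.1}$ open cells. Choose one private vertex in each. By Lemma 3.2, we may take $u=0$ and $G=2^{sn^{-1.1}}$.

If $P$ has fewer open cells, then by (1) we may take $u=sn^{-1.1}$ and $G=2^{s/n}$.

Since $sn^{-1.1}\ge n^{1.05}$, Corollary 3.6 gives a proportion of at most $2^{-3n}$ in both cases.

**Clusters with $s<n^{2.15}$.** Now $M_P$ has no short circuits or cocircuits. So all cliques are wide and all cells are plain cliques. By Lemma 3.3(b), there are $O(n^{1.15})$ cells. With $u=0$, the numerator in Corollary 3.6 is at most $2^{n+o(n)}$. We show that we may take $G=n^{n/300}$, which again gives a proportion of at most $2^{-3n}$.

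Suppose first that $M_P$ fails property 1. Up to duality there are two cases.

- There is a dependent $(r-2)$-set $F$. Put $A=\langle F\rangle$, and identify $A$ with the edge set of the complete graph on $E\setminus F$. No plain circuit contains $F$, so each plain clique meets $A$ in at most three vertices.
- There is an $r$-set $F$ of rank at most $r-2$. Let $A$ be the set of neighbours of $F$, and identify $A$ with the edge set of the complete bipartite graph between $F$ and $E\setminus F$. All cliques through $F$ are full, so none of them has a private vertex. Every other clique meets $A$ in at most two vertices.

In both cases $A\subseteq P$, and matchings correspond to stable sets. Delete from $A$ the $O(n^{1.15})$ members that lie in open cells. What remains is a graph on at most $n$ points with at least $n^2/10$ edges. For $j=\lfloor n/40\rfloor$, it has at least $(n^2/20)^j/j!\ge n^j$ matchings of size $j$.

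To each matching add one fixed private vertex from every open cell. By (2) and Lemma 3.2, the results are stable sets. They miss no open cell, as required.

Suppose instead that $M_P$ has property 1 but has $k>n/100$ full cliques. These are all plain, so $k=O(n^{1.15})$. Their intersection graph is bipartite. It has no 4-cycle: two distinct plain circuits have a union of size at least $r+1$, so at most one $(r+1)$-set contains both.

The intersection graph therefore has $O(k^{3/2})$ edges, and average degree $o(n)$. So at least $k/2$ of the cliques have at least $n/3$ private vertices. Choosing one private vertex in each open cell gives at least $(n/3)^{n/200}\ge n^{n/300}$ stable sets.

Summing over the at most $2^n$ values of $s$ completes the proof. ∎

Call a component *large* if it contains more than 20 full cliques. By (2), every other component has diameter at most 20.

Call a matroid *typical* if it is tame and satisfies the following conditions, where $c_1>0$ is an absolute constant chosen below.

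- **(T1)** At most $Nn^{-8}$ full cliques lie in large components.
- **(T2)** There are at most $Nn^{-9/4}$ full cliques.
- **(T3)** There are at least $c_1N/n$ blocks.

**Proposition 4.2.** *The proportion of matroids that are tame but not typical is at most $2^{-n}$.*

*Proof.* Fix a set $\mathcal R$ of cliques and an integer $\ell$. Consider the tame matroids in which every member of $\mathcal R$ is full, and the components containing members of $\mathcal R$ have $\ell$ full cliques in total. We claim that their proportion is at most
$$(n/3)^{-\ell}.\tag{8}$$

Given such a matroid $M$, replace these components by one private vertex from each of their full cliques. There are at least $(n/3)^\ell$ choices. By (2) and Lemma 2.1, each choice gives a matroid $M'$.

Let $\langle C\rangle$ be a full lower clique in one of the replaced components. The full cliques of $M$ that meet it, other than itself, are exactly the cliques
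$$\langle C\cup X\rangle\quad\text{with }X\in K(M')\text{ and }|C\setminus X|=1.$$
Indeed, for such an $X$ we have $C\cup X\subseteq\operatorname{cl}_M(X)$, because $C$ is a circuit. Conversely, the chosen private vertex of a full upper clique meeting $\langle C\rangle$ is such an $X$. The dual statement also holds.

Starting from $\mathcal R$, we can therefore recover all the replaced components from $M'$. This determines $M$ and the chosen vertices, and proves (8).

*Condition (T1).* Suppose the large components contain $\ell>Nn^{-8}$ full cliques. Let $\mathcal R$ contain one clique from each of them. Then $|\mathcal R|\le\ell/20$, so there are at most $(60eN/\ell)^{\ell/20}\le n^{\ell/2}$ possibilities for $\mathcal R$. By (8), summed over $\ell$, the proportion of tame matroids failing (T1) is $o(2^{-n})$.

*Condition (T2).* Suppose there are $\ell>Nn^{-9/4}$ full cliques. Let $\mathcal R$ contain one from each component that is not a block. Distinct lower cliques $\langle Z\rangle,\langle Z'\rangle\in\mathcal R$ satisfy $|Z\cup Z'|\ge r+2$, since otherwise they would meet or be adjacent. So Lemma 2.2 applies with $k=r-1$ and $t=2$.

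There are $2^{O(Nn^{-5/2}\log n)}=2^{o(\ell)}$ possibilities for $T$, and $|U|=O(n^{1/4}\ell)$. Hence there are at most $2^{O(\ell)}n^{\ell/4}$ possibilities for the lower cliques in $\mathcal R$. The same holds for the upper cliques. By (8), the proportion failing (T2) is at most
$$\sum_{\ell>Nn^{-9/4}}2^{O(\ell)}n^{-\ell/2}=o(2^{-n}).$$

*Condition (T3).* A matroid is determined by its full cliques and its blocks. Under (T2), there are $2^{o(N/n)}$ possibilities for the full cliques. By Lemma 2.2 with $k=r$ and $t=1$, the number of stable sets of size less than $c_1N/n$ is at most
$$2^{o(N/n)}\sum_{i\le c_1N/n}\binom{O(N/n)}i.$$
This is at most $2^{N/(2n)}$ if $c_1$ is small enough. By (3), the proportion satisfying (T2) but not (T3) is $o(2^{-n})$. ∎

**Proof of Theorem B.** Typical matroids have property 1. By (T2), at most $Nn^{-5/4}$ of their nonbases are not blocks. The number of blocks is at least $c_1N/n$ by (T3). It is at most $\binom n{r-1}/r=O(N/n)$, since no two blocks share an $(r-1)$-subset. The theorem follows from Propositions 4.1 and 4.2, together with the reductions (3) and (4). ∎

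## 5. Inserting a Vámos minor

### 5.1 The cost of inserting one block

For a matroid $M$ and a set $X\in V$, remove from $K(M)$ every component that meets $\Gamma[X]$, and then add $X$. By Lemma 2.1, the result is the set of nonbases of a matroid, which we call $M^X$. The set $X$ is a block of $M^X$. If $X$ is already a block of $M$, then $M^X=M$.

Let $M$ be typical, and let $W$ be its set of blocks. Apply Lemma 2.2 to $W$, with $k=r$ and $t=1$, to obtain $T$ and $U$. Call $X$ *cheap* for $M$ if:

- $\Gamma[X]$ meets no large component, and meets at most $n^{0.9}$ full cliques;
- $|T\cap\Gamma[X]|\le n^{0.9}$;
- $|U\cap\Gamma[X]|\le r+n^{0.9}$.

**Lemma 5.1.**

(a) *For every typical $M$, all but $o(N)$ sets $X\in V$ are cheap.*

(b) *Given $X$ and a matroid $M'$, at most $2^{r+o(n)}$ typical matroids $M$ have $X$ cheap and $M^X=M'$.*

*Proof.* (a) Choose $X$ uniformly at random. A given clique meets $\Gamma[X]$ for at most $n^3$ sets $X$. By (T1), $\Gamma[X]$ meets a large component with probability at most $n^{-5}$. By (T2), it meets at most $n^{3/4}$ full cliques on average. The mean of $|T\cap\Gamma[X]|$ is $O(\sqrt n)$.

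For an $(r-1)$-set $Z$, put $a_Z=|U\cap\langle Z\rangle|$. Then
$$|U\cap\Gamma[X]|\le\sum_{x\in X}a_{X-x}\le r+\sum_{x\in X}\binom{a_{X-x}}2.$$
The total $\sum_Z\binom{a_Z}2$ is the number of edges of $J[U]$, which is at most $\sqrt n\,|U|=O(N/\sqrt n)$. Each $Z$ lies in at most $n$ sets $X$. So the last sum in the display has mean $O(\sqrt n)$. Markov's inequality now gives (a).

(b) First specify the removed components that are not blocks. They consist of at most $20n^{0.9}$ cliques, all within bounded distance of $X$. Next specify $T\cap\Gamma[X]$. Together these data have $2^{o(n)}$ possibilities.

The blocks of $M'$ other than $X$ form the set $W\setminus\Gamma[X]$. So we now know $W'=(W\setminus\Gamma[X])\cup T$. Since $T\subseteq W'\subseteq W$, we have $T(W')=T$. Thus we know $T$ and $U$. The remaining blocks of $M$ form a subset of $U\cap\Gamma[X]$, and there are at most $2^{r+n^{0.9}}$ such subsets. ∎

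### 5.2 Places to insert it

A *configuration* is a tuple $\omega=(Z;A,B,C,D)$ of disjoint subsets of $E$, with $|Z|=r-4$ and $|A|=|B|=|C|=|D|=2$. Its *members* are the 70 sets in $V$ that contain $Z$ and lie in $Z\cup A\cup B\cup C\cup D$. We abbreviate $Z\cup A\cup B$ to $ZAB$, and so on.

We say that $\omega$ *displays* $V_8$ in a matroid if its members that are nonbases are exactly
$$ZAB,\quad ZAC,\quad ZBC,\quad ZAD,\quad ZBD.\tag{9}$$
In that case, contracting $Z$ and restricting to $A\cup B\cup C\cup D$ gives $V_8$.

Call $\omega$ *ready* in $M$ if the first four sets in (9) are blocks. Its *target* is the fifth set, $ZBD$. A ready configuration is *admissible* if none of its members lies in a large component, and its target is a block or is cheap.

**Lemma 5.2.** *Every typical matroid has at least $N$ admissible configurations.*

*Proof.* Blocks are pairwise nonadjacent. So the blocks inside a given $(r+2)$-set have pairwise disjoint complements in it. Likewise, the blocks containing a given $(r-2)$-set extend it by pairwise disjoint pairs. In both cases there are at most $n$ such blocks.

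A *triangle* is a tuple $(Z;A,B,C)$ of disjoint sets of sizes $r-4,2,2,2$ such that $ZAB$, $ZAC$ and $ZBC$ are blocks. Let $b_Y$ be the number of blocks inside an $(r+2)$-set $Y$. By (T3), the mean of $b_Y$ is $\Omega(n)$. An ordered triple of distinct blocks $Y\setminus A$, $Y\setminus B$, $Y\setminus C$ defines a triangle. By convexity, the number of triangles is
$$\sum_Yb_Y(b_Y-1)(b_Y-2)\ge c_2Nn^3$$
for an absolute constant $c_2>0$.

Suppose an $(r-2)$-set $F$ lies in fewer than $\varepsilon n$ blocks. Then at most $\varepsilon^2n^3$ triangles have $Z\cup A=F$. Indeed, there are at most $(\varepsilon n)^2$ choices of $B$ and $C$. These determine $Y$, and there are then at most $n$ choices of $A$.

So for a small constant $\varepsilon>0$, at least $c_2Nn^3/2$ triangles have $Z\cup A$ contained in at least $\varepsilon n$ blocks. Each of them extends to at least $\varepsilon n-2$ ready configurations. Hence there are $\Omega(Nn^4)$ ready configurations.

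Each vertex is a member of $O(n^8)$ configurations. By (T1), only $O(Nn)$ configurations have a member in a large component. So the lemma holds if at least $Nn^2$ ready configurations have a block as their target. Assume from now on that fewer do.

Call a triangle $(Z;A,B,C)$ *shared* if $(Z;A,B,C')$ is also a triangle for some $C'\ne C$. Then $(Z;A,B,C,C')$ is ready and its target is a block. So there are fewer than $Nn^2$ shared triangles, and they extend to at most $Nn^3$ ready configurations.

Each of the remaining $\Omega(Nn^4)$ ready configurations is determined by $(Z,A,B,D)$. A given set $X$ is the target of at most $n^4$ of them. To see this, note that there are at most $n^2$ choices of $A$, and that $B$ and $D$ are complements of blocks in the $(r+2)$-set $X\cup A$.

By Lemma 5.1(a), only $o(Nn^4)$ of these configurations have a target that is not cheap. So $\Omega(Nn^4)$ configurations are admissible. ∎

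### 5.3 Proof of Theorem A

Let $\mathcal F$ be the set of typical matroids of rank $r$ with no $V_8$-minor. Take $M\in\mathcal F$ and an admissible configuration $\omega$ with target $X$.

All five sets in (9) are blocks of $M^X$, since the first four have distance at least 2 from $X$. Consider 17 further members of $\omega$: the set $ZCD$, and the 16 members that contain one element from each of $A,B,C,D$. Let $M_\omega$ be obtained from $M^X$ by removing every component that contains one of these 17 sets. By Lemma 2.1, this is a matroid.

Any other member of $\omega$ consists of $Z$, one whole pair, and one element from each of two other pairs. Such a member is adjacent to one of the five blocks in (9), so it is a basis of $M_\omega$. Therefore $\omega$ displays $V_8$ in $M_\omega$.

Fix a matroid $M'$ that arises in this way. We bound the number of pairs $(M,\omega)$ with $M_\omega=M'$.

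Fix one configuration $\omega'$ that displays $V_8$ in $M'$. Since $M$ has no $V_8$-minor, $M$ and $M'$ differ on a member of $\omega'$. No large component was removed, so they differ only within bounded distance of $X$. Hence $X$ is within bounded distance of a member of $\omega'$. This leaves $n^{O(1)}$ possibilities for $X$, and so for $\omega$.

Given $\omega$, there are $n^{O(1)}$ possibilities for the at most 17 components removed from $M^X$. Given $X$ and $M^X$, either $M=M^X$, or Lemma 5.1(b) leaves at most $2^{r+o(n)}$ possibilities for $M$.

So each $M'$ arises from at most $2^{r+o(n)}$ pairs. By Lemma 5.2,
$$|\mathcal F|\cdot N\le m(n,r)\,2^{r+o(n)}.$$
Since $N\ge2^{0.999n}$ and $r\le0.51n$, this gives $|\mathcal F|\le2^{-0.48n}m(n,r)$. The theorem now follows from Propositions 4.1 and 4.2, together with the reductions (3) and (4). ∎

### 5.4 Proof of Corollary C

*Connectivity.* Suppose $M$ has property 1 of Theorem B. By duality, assume $r\le n/2$. For a set $A$ with $|A|\le n/2$, consider the connectivity function
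$$\lambda(A)=\operatorname{rk}(A)+\operatorname{rk}^*(A)-|A|.$$
If $|A|\le r-2$, then $\lambda(A)=|A|$. Otherwise $\lambda(A)\ge(r-2)+(|A|-2)-|A|=r-4$. So $M$ is $(r-3)$-connected. Almost all matroids have rank $n/2+O(\sqrt n)$ [PP2], and the first claim follows.

*Asymmetry.* By [PP4], the automorphism group of almost every matroid is trivial or generated by a transposition. So it suffices to bound the number of typical matroids $M$ that have a transposition $(i\,j)$ as an automorphism.

No block of such an $M$ contains exactly one of $i$ and $j$, since it would be adjacent to its image. By Lemma 5.1(a), at least $N/3$ cheap sets $X$ contain exactly one of $i$ and $j$. For each of them, $X$ is the only block of $M^X$ with this property. So $M^X$ and $\{i,j\}$ determine $X$.

By Lemma 5.1(b), the proportion of such matroids $M$ is at most $3n^22^{r+o(n)}/N=o(1)$. ∎

## 6. Doubly exponentially many algebraic matroids

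We now prove Theorem D. As in Lindström's constructions (see [BDP, Car]), we use powers of Frobenius. Here one field element involves exponentially many such powers, and each power controls one dependence. The polynomials $f_R$ below are modelled on the decoding of matching vector codes [DGY].

Let $k=\overline{\mathbb F}_p$, let $d\ge1$, and put $\mathcal S=\binom{[2d]}d$. Choose distinct primes $\ell_R>d$ for $R\in\mathcal S$. Let $\theta_R$ generate the multiplicative group of $\mathbb F_{p^{\ell_R}}$, and put
$$q_R=p^{\prod_{R'\ne R}\ell_{R'}},\qquad\lambda_R=\theta_R^{\,q_R-1}.$$
The $q_R$ are distinct powers of $p$. We have $\theta_{R'}^{\,q_R-1}=1$ for $R'\ne R$. Since $\gcd(p^{\ell_R}-1,q_R-1)=p-1$, the order of $\lambda_R$ is $(p^{\ell_R}-1)/(p-1)>d$.

For $j\in[2d]$ put $t_j=\prod_{R\ni j}\theta_R$, and for $S\in\mathcal S$ put $t_S=\prod_{j\in S}t_j$. Then $t_S^{\,q_R-1}=\lambda_R^{|R\cap S|}$. Define
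$$f_R(z)=\prod_{a=0}^{d-1}(z-\lambda_R^a)=\sum_{i=0}^dc_{R,i}z^i.$$
It follows that
$$f_R\big(t_S^{\,q_R-1}\big)\ne0\iff R=S.\tag{10}$$

Fix any family $\mathcal A\subseteq\mathcal S$, and put $L=2d^2$. Define additive polynomials $\psi_0,\dots,\psi_L$ by
$$\psi_{2di}(x)=\sum_{R\in\mathcal A}c_{R,i}\,x^{q_R}\qquad(0\le i\le d),$$
and $\psi_m=0$ if $2d\nmid m$.

Let $x_0,\dots,x_L,y_1,\dots,y_L$ be independent indeterminates, and put $y_0=\psi_0(x_0)$. Let $j(m)\in[2d]$ be the residue of $m$ modulo $2d$. Let $M_{\mathcal A}$ be the algebraic matroid over $k$ of the $8d^2+1$ labelled elements
$$x_m-t_{j(m)}^{\epsilon}x_{m-1},\qquad y_m-t_{j(m)}^{\epsilon}y_{m-1}-\psi_m(x_m),\qquad y_L,$$
where $1\le m\le L$ and $\epsilon\in\{0,1\}$.

For $S\in\mathcal S$, let $I_S$ consist of the $2L$ elements of the first two kinds in which $\epsilon=1$ exactly when $j(m)\in S$. Together with $x_0$, these elements generate the polynomial ring in all $2L+1$ indeterminates. So $x_0$ is transcendental over $k(I_S)$.

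Solve recursively for the $x_m$ and $y_m$. Since the $\psi_m$ are additive, $y_L$ is the sum of a polynomial in the elements of $I_S$ and the polynomial
$$\sum_{i=0}^dt_S^{\,d-i}\,\psi_{2di}\big(t_S^{\,i}x_0\big)=t_S^{\,d}\sum_{R\in\mathcal A}f_R\big(t_S^{\,q_R-1}\big)\,x_0^{q_R}.$$
By (10), $y_L$ is algebraic over $k(I_S)$ if and only if $S\notin\mathcal A$.

So $M_{\mathcal A}$ determines $\mathcal A$, and we obtain $2^{\binom{2d}d}$ distinct algebraic matroids. Take $d=\lfloor\sqrt{(n-1)/8}\rfloor$ and add loops to reach $n$ elements. Since
$$\binom{2d}d=2^{(1-o(1))\sqrt{n/2}}\ge2^{0.7\sqrt n},$$
the first statement of Theorem D follows. The second follows from Nelson's bound $2^{n^3/4}$ on the number of linear matroids. ∎
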